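\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{BVP}[theorem]{Boundary Value Problem}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{condition}[theorem]{Regularity Condition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bigO}{\mathcal{O}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\title{Bulk universality and uniqueness of Gibbs measures\\ for dimers on non-periodic isoradial graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
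We study the dimer model with critical weights on a bipartite isoradial graph with bounded angles, without periodicity or any other symmetry. Suppose that the heights along a circle of radius $n$ are within $\epsilon n$ of one of the explicit profiles $h_\zeta$, $|\zeta|<1$. We prove that the local statistics at the centre are then given by Kenyon's local formula up to an error $\bigO(\sqrt{\epsilon+1/n})$, uniformly in the graph and in the boundary condition. It follows that every such graph carries exactly one Gibbs measure with asymptotic profile $h_\zeta$. It also follows that on Penrose graphs, and on lattices with random train track angles, the local statistics in an arbitrary domain are determined by the gradient of the limit shape at every point of differentiability that is not frozen. The proof reduces the Kasteleyn equation to a scalar function that obeys the argument principle. A vanishing lemma, proved by counting sign changes, takes the place of an explicit solution.
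\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

We consider the dimer model on a bipartite isoradial graph $\G$ that need not be periodic. Let $\mathcal R$ be an edge-to-edge tiling of $\C$ by rhombi with unit sides. Its vertices are divided into \emph{white vertices}, \emph{black vertices} and \emph{faces}, so that in each rhombus a white vertex is opposite a black one and the other two vertices are faces. The edges of $\G$ are the white-black diagonals. For an edge $e=wb$, we write the two faces of its rhombus as
\begin{equation}
f_e=w+\alpha_e,\qquad f'_e=w+\alpha'_e,\qquad \text{where}\quad \alpha'_e=e^{2i\theta_e}\alpha_e,\quad 0<\theta_e<\pi/2 .
\end{equation}
The dimer model on a finite subgraph of $\G$ is the random perfect matching $M$ with law
\begin{equation}\label{eq:model}
\Prob(M)=\frac1{\mathcal Z}\prod_{e\in M}\sin\theta_e .
\end{equation}
Its height function $h$ is defined on the faces, up to a constant, by
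\begin{equation}\label{eq:height}
h(f'_e)-h(f_e)=1_{e\in M}-\theta_e/\pi .
\end{equation}
We ask how the boundary of the subgraph affects the statistics of $M$ far away from it.

On periodic graphs this question has a long history. Cohn, Kenyon and Propp \cite{CKP} proved that the rescaled height function of a domino tiling has a deterministic limit. They conjectured that the local statistics are given by the translation invariant Gibbs measure with the local slope. These measures were classified by Sheffield \cite{She} and computed in \cite{KOS}. Laslier \cite{Las} showed that local limits on the hexagonal lattice are stable under bounded changes of the boundary heights. Aggarwal \cite{Agg} proved the conjecture on that lattice for arbitrary domains, without an explicit rate, by a coupling with the non-intersecting walks of \cite{GP}. See \cite{BBG,Hua} for recent results on special families of domains.

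Much less is known without periodicity. Kenyon \cite{Ken02} found a local formula for an inverse of the Kasteleyn operator on every isoradial graph, and de Tili\`ere \cite{dT} built a Gibbs measure from it. The formula belongs to a family with one complex parameter \cite{KO,BCdT}. Finite domains have been analysed when they are exactly solvable, like the Aztec diamond \cite{BdT}, or when they come from spanning trees \cite{BLR}. The general theory of \cite{CLR} takes a priori bounds on the inverse Kasteleyn matrix as input. We know of no result for general boundary conditions on a non-periodic graph, and of no uniqueness theorem for its Gibbs measures. The classification in \cite{She} and the coupling in \cite{Agg} both depend on translation invariance.

In this paper we prove such results for all isoradial graphs with bounded angles.

\subsection{Statement of main results}

The following condition is assumed throughout.

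\begin{condition}[Bounded angles]
There is $\theta_0>0$ such that all angles of all rhombi lie in $[\theta_0,\pi-\theta_0]$.
\end{condition}

Orient each side of $\mathcal R$ from a white vertex to a face, or from a face to a black vertex. Opposite sides of a rhombus then carry the same unit vector. For $\zeta$ in the unit disc $\D$, there is thus a function $\Phi_\zeta$ on the vertices of $\mathcal R$, zero at a base vertex, that increases by
\begin{equation}\label{eq:Phi}
-\log(1-\alpha\zeta)
\end{equation}
along every oriented side with vector $\alpha$. We extend it affinely to each rhombus and put $h_\zeta=\pi^{-1}\Im\Phi_\zeta$. These profiles play the role of linear functions. In particular $h_0=0$.

A \emph{dimer measure on} an open set $U$ is the law of a random matching that covers all vertices in $U$ and has the Gibbs property there. This means the following. If a finite set $W$ of white vertices lies in $U$ together with its neighbours, then, given the edges of $M$ that do not meet $W$, the remaining edges have the law \eqref{eq:model}. The dimer model on any finite subgraph that contains $\G\cap U$ is an example. A \emph{Gibbs measure} is a dimer measure on $\C$.

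For distinct edges $e_i=w_ib_i$ we write
\begin{equation}\label{eq:corr}
\mathsf P_\zeta(e_1,\dots,e_l)=\prod_{i=1}^lK(w_i,b_i)\,\det\big(G_\zeta(b_i,w_j)\big)_{i,j=1}^l ,
\end{equation}
where $K$ and $G_\zeta$ are defined in \eqref{eq:K} and \eqref{eq:G} below.

\begin{theorem}\label{thm:main}
Let $|\zeta|\le\varrho<1$, $R>0$, $n\ge R+1$ and $o\in\C$. Let $\Prob$ be a dimer measure on $B(o,n+20)$, and let $\mathcal A$ be the set of faces within distance $10$ of $\partial B(o,n)$. Suppose that
\begin{equation}
\Prob\Big(\osc_{\mathcal A}\,(h-h_\zeta)>\epsilon n\Big)\le\delta .
\end{equation}
Then for all distinct edges $e_1,\dots,e_l$ in $B(o,R)$,
\begin{equation}
\big|\Prob(e_1,\dots,e_l\in M)-\mathsf P_\zeta(e_1,\dots,e_l)\big|\le C\big(\delta+\sqrt{\epsilon+1/n}\,\big),
\end{equation}
where $C$ depends only on $\theta_0$, $\varrho$ and $R$.
\end{theorem}

Our second result is a uniqueness theorem that assumes no invariance, either of the graph or of the measure.

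\begin{theorem}\label{thm:unique}
For each $\zeta\in\D$ there is exactly one Gibbs measure on $\G$ under which $n^{-1}\osc_{B(0,n)}(h-h_\zeta)\to0$ in probability. Its correlations are given by \eqref{eq:corr}.
\end{theorem}

To speak of slopes, we need the graph to be homogeneous on large scales.

\begin{condition}[Homogeneity]\label{cond:hom}
For each $\zeta\in\D$ there is a real-linear map $\Phi^\infty_\zeta:\C\to\C$ such that $\Phi_\zeta(x)=\Phi^\infty_\zeta(x)+o(|x|)$ as $x\to\infty$.
\end{condition}

Under this condition we denote by $s(\zeta)\in\R^2$ the gradient of $\pi^{-1}\Im\Phi^\infty_\zeta$, and we put $\mathcal L=s(\D)$.

\begin{theorem}\label{thm:domains}
Assume Regularity Condition \ref{cond:hom}. Then $s$ is a diffeomorphism from $\D$ onto the bounded open convex set $\mathcal L$. Let $U$ be an open disc, and let $\Prob_n$ be the dimer model on any finite subgraph that contains $\G\cap nU$ and has a perfect matching.
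\begin{enumerate}
\item Along a subsequence, and with suitable additive constants, $n^{-1}h(n\,\cdot)$ converges in probability, locally uniformly in $U$, to a deterministic Lipschitz function $\mathfrak h$.
\item If $\mathfrak h$ is differentiable at $x_0$, then $\nabla\mathfrak h(x_0)\in\overline{\mathcal L}$.
\item If moreover $\nabla\mathfrak h(x_0)=s(\zeta)\in\mathcal L$ and $x_n/n\to x_0$, then along this subsequence, for every $R$,
\[
\max_{e_1,\dots,e_l\subset B(x_n,R)}\big|\Prob_n(e_1,\dots,e_l\in M)-\mathsf P_\zeta(e_1,\dots,e_l)\big|\to0 .
\]
\end{enumerate}
\end{theorem}

\begin{rmk}
Here are two non-periodic examples for Theorem \ref{thm:domains}.

Cut each tile of a Penrose rhombus tiling into four rhombi. Colour the centres white and the original vertices black. An original side with direction $\alpha$ changes $\Phi_\zeta$ by $\log\frac{1+\alpha\zeta}{1-\alpha\zeta}$. The lift of the tiling to $\Z^5$ stays within bounded distance of a plane \cite{dB}, so Regularity Condition \ref{cond:hom} holds.

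Alternatively, start from the square or hexagonal lattice. Rotate the vectors of its train tracks (see below) by small independent random angles, identically distributed in each family of parallel tracks. The condition then holds almost surely by the law of large numbers, and the theorem is a quenched statement.

The unperturbed lattices, which are the setting of \cite{CKP,Agg}, are included as well.
\end{rmk}

\begin{rmk}
We say nothing about frozen points, where $\nabla\mathfrak h\in\partial\mathcal L$. We also do not prove a variational principle on non-periodic graphs, which is why Theorem \ref{thm:domains} involves a subsequence. We do not claim that the exponent $1/2$ in Theorem \ref{thm:main} is optimal.
\end{rmk}

\subsection{The Kasteleyn operator and the limiting kernel}

A \emph{train track} is a maximal strip of rhombi glued along parallel sides. These sides share one vector $\alpha$, and we fix a square root $\eta$ of it for each track. Let $g_0$ be the function on the vertices of $\mathcal R$ that equals $1$ at the base vertex and is multiplied by $\eta$ along each oriented side. Define
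\begin{equation}\label{eq:K}
g_\zeta=g_0e^{\Phi_\zeta},\qquad K(w,b)=\Im(\eta'_e\overline{\eta_e})=\pm\sin\theta_e\quad\text{for } e=wb,
\end{equation}
and $K(w,b)=0$ if $w$ and $b$ are not adjacent. The ratio $g_\lambda(b)/g_\lambda(w)$ is rational in $\lambda$, with poles on the unit circle. The limiting kernel is
\begin{equation}\label{eq:G}
G_\zeta(b,w)=\frac2\pi\,\Re\int_\tau^\zeta\frac{g_\lambda(b)}{g_\lambda(w)}\,d\lambda,\qquad \tau=-\frac{\overline{b-w}}{|b-w|},
\end{equation}
where the path runs inside $\D$.

The real matrix $K$ is gauge equivalent to the matrix of dual edge vectors $\alpha'_e-\alpha_e$ used in \cite{Ken02}; see \eqref{eq:chord}. We use three known facts about these objects.
\begin{enumerate}
\item[(K1)] \cite{Kas,Ken97,Ken02} Suppose that a finite induced subgraph has a perfect matching and that none of its cycles surrounds a vertex outside it. Then the restriction of $K$ to the subgraph is invertible. The correlations of \eqref{eq:model} are given by \eqref{eq:corr} with this inverse in place of $G_\zeta$.
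\item[(K2)] \cite[Section 3]{Ken02} Any two vertices of $\mathcal R$ are joined by a path that crosses no train track twice. The steps of such a path lie in an open half-plane.
\item[(K3)] \cite[Theorem 4.2]{Ken02} $\sum_bK(w',b)G_0(b,w)=\delta_{w,w'}$.
\end{enumerate}

\subsection{Strategy and organization}

By (K1), Theorem \ref{thm:main} is a statement about a boundary value problem for $K$. This problem is not self-adjoint, and for a general boundary it has no explicit solution. Wang and Xu \cite[Section 6]{WX} met the same difficulty for a model Riemann-Hilbert problem attached to Muttalib-Borodin ensembles. They prove a vanishing lemma by encoding a homogeneous solution in a scalar function and then using its sign changes, as one does for Chebyshev systems, in place of a Hermitian structure.

Our argument shares with theirs the use of sign changes to prove a vanishing lemma. We encode a real solution $u$ of $Ku=0$ in a complex function $F_u$. The boundary condition makes $u$ change sign along the boundary as often as any solution can, and this leaves no room for a zero of $F_u$. That is our vanishing lemma, Lemma \ref{lem:vanishing}. Wang and Xu finish with a sign-definite integral, whereas we finish with a winding number. The winding number has the advantage of also identifying $\arg F_u$ with the height function on the boundary. We then show that $\log F_u$ varies slowly in the interior, and deduce the asymptotics of the inverse of $K$.

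Several ingredients are borrowed. The values of $F_u$ are essentially the complex values of t-holomorphic functions in \cite{CLR}; see also \cite{KS}. Counting sign changes of solutions of $Ku=0$ goes back to the maximum principle of \cite{KOS}. The bound on boundary sign changes is a form of total positivity \cite{GK,Pos}. The interior estimate follows the compactness method of Avellaneda and Lin \cite{AL} and of Savin \cite{Sav}, with a planar argument of Serrin \cite{Ser}.

Section \ref{sec:exp} collects estimates for $g_\zeta$ and $G_\zeta$. Section \ref{sec:scalar} constructs $F_u$ and states the vanishing lemma. Section \ref{sec:asy} contains the asymptotic analysis, and Section \ref{sec:proofs} proves the three theorems. The vanishing lemma is proved in Section \ref{sec:vanishing}, using only Sections \ref{sec:exp} and \ref{sec:scalar}. Appendix \ref{app:compact} contains a compactness lemma.

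\paragraph{Notations}
We write $B(x,r)$ for an open disc and $\osc=\sup-\inf$. The constants $c,C>0$ and those in $\bigO(\cdot)$ depend only on $\theta_0$ and $\varrho$, unless we say otherwise. Once $\zeta$ is fixed we abbreviate
\[
g=g_\zeta,\qquad p(\alpha)=\frac{\alpha}{1-\alpha\zeta},\qquad \ell=\partial_\lambda\Phi_\lambda\big|_{\lambda=\zeta}.
\]

\section{Discrete exponentials and the limiting kernel}\label{sec:exp}

The map $p$ takes the unit circle to a circle and preserves its orientation. The function $\ell$ increases by $p(\alpha)$ along an oriented side with vector $\alpha$. For $|\lambda|\le(1+\varrho)/2$, each derivative $\partial_\lambda^j\Phi_\lambda(x)$ is Lipschitz in $x$, with a constant that depends only on $j$, $\theta_0$ and $\varrho$.

For an edge $e=wb$ we compute
\begin{equation}\label{eq:chord}
K(w,b)\frac{g(b)}{g(w)}=\frac{\alpha'_e-\alpha_e}{2i(1-\alpha_e\zeta)(1-\alpha'_e\zeta)}=\frac{p(\alpha'_e)-p(\alpha_e)}{2i}.
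\end{equation}
The right-hand side telescopes around every white vertex and around every black vertex. Hence
\begin{equation}\label{eq:null}
\sum_bK(w,b)g_\zeta(b)=0,\qquad \sum_wg_\zeta(w)^{-1}K(w,b)=0\qquad\text{for all }\zeta\in\D .
\end{equation}
Since $G_\zeta-G_0$ is the real part of an integral from $0$ to $\zeta$, (K3) holds for every $G_\zeta$. Integrating \eqref{eq:chord} gives
\begin{equation}\label{eq:omega}
\omega_\zeta(e):=K(w,b)G_\zeta(b,w)=\theta_e/\pi+h_\zeta(f'_e)-h_\zeta(f_e).
\end{equation}
This number is the harmonic measure of the arc from $\alpha_e$ to $\alpha'_e$, seen from $\bar\zeta$. So $0<\omega_\zeta<1$, and $\omega_\zeta$ sums to $1$ at each vertex of $\G$.

\begin{lemma}\label{lem:path}
Any two vertices $x,y$ of $\mathcal R$ are joined by a path whose steps lie in a closed arc $A$ of the unit circle of length $\pi-\theta_0$.
\end{lemma}

\begin{proof}
Take the path from (K2). It suffices to show that any two of its steps $v,v'$ form an angle of at most $\pi-\theta_0$. They cross tracks $T,T'$ that separate $x$ from $y$. If the tracks share a rhombus, the claim is the bound on its angles.

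Otherwise the sides of $T$ and $T'$ that contain $y$ are nested, say that of $T'$ inside that of $T$. The midline of $T$ is a graph over the line $v^\perp$ with slope at most $\cot\theta_0$, and likewise for $T'$. So the ray from $y$ in direction $v'$ never crosses $T'$, and hence never crosses $T$. But every ray from $y$ that makes an angle less than $\theta_0$ with $-v$ does cross $T$.
\end{proof}

\begin{lemma}\label{lem:est}
For all $x,y\in\C$, and for all black $b$ and white $w$,
\begin{equation}\label{eq:est}
|\ell(x)-\ell(y)|\ge c|x-y|-C,\qquad |G_\zeta(b,w)|\le\frac{C}{1+|b-w|}\left|\frac{g(b)}{g(w)}\right| .
\end{equation}
\end{lemma}

\begin{proof}
We may take $x$ and $y$ to be vertices, joined as in Lemma \ref{lem:path}. Sides traversed along their orientation have vectors $\alpha\in A$. The other sides have vectors $\beta\in-A$. The two numbers of sides differ by at most $2$, and there are exactly two more $\alpha$'s when $(x,y)=(w,b)$. We group the sides into at least $|x-y|/2-1$ pairs $(\alpha,\beta)$, with at most two sides left over.

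We use an elementary fact. Suppose two arcs of a circle are separated at both ends by gaps of angle at least $c$, and let $\varphi$ be the angular distance from the midpoint of the first arc. Then every value of $\cos\varphi$ on the first arc exceeds every value on the second by at least $1-\cos c$. Applied to $p(A)$ and $p(-A)$, this shows that all differences $p(\alpha)-p(\beta)$ have a component at least $c$ in one common direction. The first bound follows.

For the second bound, note that $g_\lambda(b)/g_\lambda(w)$ is a product of factors $(\bar\eta-\eta\lambda)^{\pm1}$ of total degree $-2$. So the integrand of \eqref{eq:G}, with $d\lambda$, is purely imaginary along the unit circle. Its poles lie in the conjugate arc $\bar A$, while $\tau\in-\bar A$. We may therefore move $\tau$ to any point of $-\bar A$.

Let $\psi$ be an automorphism of $\D$ with $\psi(\zeta)=0$. Choose $\tau$ so that $\psi(\tau)$ is the midpoint of $\psi(-\bar A)$, and integrate along $\psi(\lambda)=t\psi(\tau)$, $0\le t\le1$. By the invariance of cross-ratios and the fact above,
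\[
\left|\frac{1-\beta\lambda}{1-\alpha\lambda}\right|\Big/\left|\frac{1-\beta\zeta}{1-\alpha\zeta}\right|=\frac{|t\psi(\tau)-\psi(\bar\beta)|}{|t\psi(\tau)-\psi(\bar\alpha)|}\le e^{-ct}.
\]
The two remaining factors are bounded, because the path keeps a distance $c$ from $\bar A$. Integration in $t$ gives the result.
\end{proof}

\section{Reduction of the boundary value problem to a scalar function}\label{sec:scalar}

\subsection{The contour $\Gamma$ and the boundary value problem}

A side $wf$ of $\mathcal R$ that joins a white vertex to a face lies between two consecutive neighbours $b,b'$ of $w$. We call the broken line from $b$ through the midpoint of $wf$ to $b'$ an \emph{arc}. The arcs cut the plane into closed cells, one cell $\Delta_w$ for each white vertex and one cell $\Delta_f$ for each face. Each arc separates a white cell from a face cell.

Fix $o$ and a large $n$. Form the union of the cells $\Delta_w$ with $|w-o|<n$ and of the face cells that border only such white cells. Take the component of its interior that contains $o$, and let $\Gamma$ be the outer boundary of this component. Then $\Gamma$ is a Jordan curve within distance $5$ of $\partial B(o,n)$, and each of its arcs has its white cell on the inside. We denote by $D_\Gamma$ the closed region bounded by $\Gamma$, and by $W_\Gamma$ and $B_\Gamma$ the white and black vertices in $D_\Gamma$. The set $B_\Gamma$ consists exactly of the neighbours of $W_\Gamma$.

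Let $b_1,\dots,b_N$ be the black vertices on $\Gamma$ in counterclockwise order, with the index extended periodically. The arc from $b_j$ to $b_{j+1}$ passes through the midpoint $z_j$ of a side $w_jf_j$.

Consider a matching that covers $B(o,n+20)$. Let $I\subset\{b_1,\dots,b_N\}$ be the set of vertices of $B_\Gamma$ that are matched to white vertices outside $\Gamma$. Its size is $k=|B_\Gamma|-|W_\Gamma|$. Let $\Theta_j$ be the sum of $\theta_e$ over the edges from $b_j$ to white vertices outside $\Gamma$. By \eqref{eq:height},
\begin{equation}\label{eq:bdheight}
h(f_j)-h(f_{j-1})=\Theta_j/\pi-1_{b_j\in I}.
\end{equation}

\begin{BVP}\label{bvp}
Given $w\in W_\Gamma$, find $u:B_\Gamma\to\R$ such that $Ku=\delta_w$ on $W_\Gamma$ and $u=0$ on $I$.
\end{BVP}

Fact (K1) applies to the subgraph on $W_\Gamma\cup(B_\Gamma\setminus I)$. So the problem has a unique solution, which we denote by $K_I^{-1}(\cdot,w)$. We call $u:B_\Gamma\to\R$ \emph{null} if $Ku=0$ on $W_\Gamma$. By (K1) again, there is exactly one null function with any prescribed values on $I$.

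\subsection{Construction of the function $F_u$}

\paragraph{Subdivision of the cells}
Let $w\in W_\Gamma$ have sides $\alpha_1,\dots,\alpha_d$ in counterclockwise order, where $d\ge3$. Identify $\Delta_w$, preserving orientation, with the convex polygon with vertices $p(\alpha_1),\dots,p(\alpha_d)$, in such a way that the neighbours of $w$ become the midpoints of its sides. Triangulate this polygon by diagonals.

The black vertices and the midpoints of the diagonals are called \emph{nodes}. We extend any function $u$ on $B_\Gamma$ to the new nodes. For the diagonal from $p(\alpha_i)$ to $p(\alpha_j)$, $i<j$, its value is the sum of $K(w,b)u(b)$ over the neighbours $b$ between $\alpha_i$ and $\alpha_j$. We extend $g$ in the same way. By \eqref{eq:chord}, the value of $g$ at the midpoint of any side or diagonal is a real multiple of $ig(w)$ times that chord.

In each triangle of the triangulation, join the three nodes. We call the resulting triangle \emph{flat}. If $(Ku)(w)=0$, the values of $u$ at its three nodes satisfy the same real linear relation as the values of $g$.

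The rest of $\Delta_w$ consists of one polygon for each $i$, whose nodes are the midpoints of the chords that issue from $p(\alpha_i)$. These polygons and the face cells have the following property.
\begin{quote}
$(*)$ As we go once counterclockwise through the nodes $y$ of the polygon, the line $\R g(y)$ turns counterclockwise through a total angle $\pi$, in steps of size at least $c$.
\end{quote}
For the chords from $p(\alpha_i)$ this is clear. For a face cell $\Delta_f$, the nodes are $b=f+\alpha$ and $g(b)^2=g(f)^2\alpha/(1-\alpha\zeta)^2$. The argument of $\alpha/(1-\alpha\zeta)^2$ increases by $2\pi$ as $\alpha$ goes around the circle, at a rate bounded below, which gives $(*)$.

Cut all these polygons into triangles by diagonals, except those with only two nodes, which we call digons. The new triangles inherit $(*)$, and we call them \emph{turning}. Now $D_\Gamma$ is divided into flat triangles, turning triangles and digons.

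\paragraph{Definition of $F_u$}
Mark one point on each side of this subdivision, choosing the points $z_j$ on $\Gamma$. If the side joins the nodes $y$ and $y'$, then $g(y)/g(y')\notin\R$. We define $F_u$ at the mark as the solution of
\begin{equation}\label{eq:F}
\Re\big(g(y)F_u\big)=u(y),\qquad \Re\big(g(y')F_u\big)=u(y').
\end{equation}

In each triangle, join the three marks to form a \emph{middle triangle}, and extend $F_u$ affinely over it. In each digon, join the two marks by a segment, on which $F_u$ is constant. What remains is one region for each node $y$, which we call its \emph{star}. It is a cone with apex $y$ over a chain of segments, and the chain is closed unless $y\in\Gamma$. We let $F_u(y)$ be the value at one fixed mark of the chain, and we extend $F_u$ affinely along the rays of the cone. All these pieces are understood up to homeomorphism. They have bounded diameter, and a bounded number of them meet any unit disc.

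The function $F_u:D_\Gamma\to\C$ is continuous, depends real-linearly on $u$, and has the following properties.
\begin{enumerate}
\item[(F1)] On the star of $y$, the function $F_u$ takes values in the line $\{\Re(g(y)F)=u(y)\}$.
\item[(F2)] If $u=\Re(g\phi)$ for a complex function $\phi$ on $B_\Gamma$, then for every $a\in\C$,
\[
|F_u(x)-a|\le C\max_{|b-x|\le C}|\phi(b)-a| .
\]
In particular $F_{\Re(ag)}\equiv a$.
\item[(F3)] On a middle triangle, $F_u$ is either constant or a homeomorphism onto a triangle with all angles at least $c$. It is constant inside the flat triangles of $\Delta_w$ if $(Ku)(w)=0$. Inside a turning triangle it is constant or preserves orientation.
\end{enumerate}
Only the last statement needs a comment. The three sides of the image lie on the lines in (F1), which have directions $i\overline{g(y)}$. By $(*)$ these lines turn clockwise through a total angle $\pi$. This is how the lines of the successive sides of a positively oriented triangle turn.

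\subsection{Argument principle}

We call $u$ \emph{generic} if it vanishes at no node. For any $u$, the function $u-\Re(ag)$ is generic for all $a$ outside finitely many lines, and its scalar function is $F_u-a$.

\begin{lemma}\label{lem:arg}
Let $u:B_\Gamma\to\R$.
\begin{enumerate}
\item Let $u$ be generic, let $\Omega\subset D_\Gamma$ be open, and let $F_u\ne0$ on $\partial\Omega$. Suppose that $(Ku)(w)=0$ whenever $\Delta_w\cap\Omega$ contains a zero of $F_u$. Then $\deg(F_u,\Omega,0)$ equals the number of zeros of $F_u$ in $\Omega$.
\item Let $u\not\equiv0$, and let $Z$ be a connected component of $\{F_u=0\}$. Then there are arbitrarily small $a$ such that $u-\Re(ag)$ is generic and $F_u-a$ has a zero in any prescribed neighbourhood of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
In part 1, (F1) shows that the stars contain no zeros. By (F3), every zero lies inside the middle triangle of a turning triangle and has local degree $1$.

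For part 2, it suffices to show that $Z$ meets a middle triangle on which $F_u$ is not constant, since the image of that triangle has interior. Suppose it does not. Then $Z$ contains every middle triangle and every digon segment that it meets.

On a star, $F_u$ is a real function along a line, affine on the rays, and its value at the apex is also taken on the chain. So every component of each of its level sets reaches the chain. Hence if $Z$ meets a star, it meets the chain. It then contains the whole chain, segment by segment, and so it contains the star. Thus $Z$ contains every piece that it meets, and $Z=D_\Gamma$. This forces $u\equiv0$.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $u$ and $u'$ be null, and let $\Omega\subset D_\Gamma$ be open. Suppose that $F_u$ and $F_{u'}$ have no zeros on $\overline\Omega$, and that $\chi$ is a continuous branch of $\arg(F_u/F_{u'})$ there. If $\chi<\pi$ on $\partial\Omega$, then $\chi<\pi$ in $\Omega$.
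\end{lemma}

\begin{proof}
Suppose not. Choose $\chi_0\in(0,\pi)$ with $\chi<\chi_0$ on $\partial\Omega$, and let $\Omega'=\{\chi>\chi_0\}$. There is $x\in\Omega'$ with $\chi(x)=\pi$, so $F_{u+tu'}(x)=0$ for some $t>0$. On $\partial\Omega'$ we have $\chi=\chi_0$, so none of the functions $F_{u+t'u'}$, $t'\ge0$, vanishes there. Hence $F_{u+tu'}$ has the same degree on $\Omega'$ as $F_u$, namely $0$. The same is true of $F_{u+tu'}-a$ for small $a$. The two parts of Lemma \ref{lem:arg} now contradict each other.
\end{proof}

Take $u'=\Re(ag)$ with any $|a|=1$, and also exchange the roles of $u$ and $u'$. We find that \emph{if $u$ is null and $F_u$ has no zeros, then $\arg F_u$ attains its maximum and its minimum on $\Gamma$.}

\subsection{Statement of the vanishing lemma}

Define signs $\sigma_j$, $j\in\Z$, by $\sigma_1=1$ and
\begin{equation}
\sigma_{j+1}=-\sigma_j\sgn\big(K(w_j,b_j)K(w_j,b_{j+1})\big).
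\end{equation}
Write $I=\{b_{i_1},\dots,b_{i_k}\}$ with $1\le i_1<\dots<i_k\le N$. We will see in Lemma \ref{lem:angles} that $k\ge2$. For a function $u$, put
\begin{equation}\label{eq:y}
y_m=(-1)^m\sigma_{i_m}u(b_{i_m})\quad(1\le m\le k),\qquad y_{m+k}=-y_m\quad(m\in\Z).
\end{equation}
We say that $u$ is \emph{alternating} if some $k-1$ consecutive numbers $y_m$ are all positive. This is an open condition, and it involves only the values of $u$ on $I$.

\begin{lemma}[vanishing lemma]\label{lem:vanishing}\hfill
\begin{enumerate}
\item Let $u$ be alternating. Suppose that $u$ is null, or that $Ku=0$ on $W_\Gamma\setminus\{w\}$ and $F_u$ has no zeros in $\Delta_w$. Then $F_u$ has no zeros in $D_\Gamma$.
\item If $u$ is alternating and null, then
\[
\osc_\Gamma\,\arg F_u\le\pi\osc_j\,(h-h_\zeta)(f_j)+C .
\]
\item Let $u=K_I^{-1}(\cdot,w)$. If $F_u$ has no zeros on a circle that lies inside $\Gamma$ and surrounds $\Delta_w$, then its winding number along that circle is negative.
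\end{enumerate}
\end{lemma}

Let $V$ be the two-dimensional space of null functions with $y_m=\Re(ae^{i\pi m/k})$, $a\in\C$. Every nonzero element of $V$ is alternating. So part 1 says that the homogeneous problem $u\in V$, $F_u(x)=0$ has only the trivial solution. Therefore
\begin{equation}\label{eq:solv}
\text{for every $x\in D_\Gamma$, the map $u\mapsto F_u(x)$ is a bijection from $V$ onto $\C$.}
\end{equation}

\section{Asymptotic analysis of the boundary value problem}\label{sec:asy}

\subsection{Local model solutions}

We first construct exact null functions whose phases are approximately quadratic.

\begin{lemma}\label{lem:model}
Fix a harmonic polynomial $q(z)=\Im(az+a'z^2)$ with $a'\ne0$. Let $\overline{B(x_0,r)}\subset D_\Gamma$ with $r\ge1$, let $\xi\in\D$ and $\delta>0$, and suppose that $\varepsilon=|\xi-\zeta|+\delta/r$ is small enough. Then for each $\varphi\in\R$ there is a null function $u_\varphi$ such that $F_{u_\varphi}$ has no zeros on $\overline{B(x_0,r)}$ and, on this disc,
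\begin{equation}\label{eq:modelphase}
\arg F_{u_\varphi}=\varphi+\Im(\Phi_\xi-\Phi_\zeta)+\delta\,q\Big(\frac{\ell-\ell(x_0)}r\Big)+\bigO\big(\varepsilon(1+\delta)\big).
\end{equation}
The constants may depend on $q$, but not on $\varphi$.
\end{lemma}

\begin{proof}
Replace $\Phi_\lambda$ by $\Phi_\lambda-\Phi_\lambda(x_0)$, which only shifts $\varphi$. Put
\[
\xi_1=\xi+\frac{a\delta}r,\qquad \nu^2=\frac{a'}{|a'|},\qquad \Lambda=\frac{r^2}{2|a'|\delta},\qquad t_0=\frac{1-\varrho}{10},
\]
so that $r/\Lambda=\bigO(\varepsilon)$. Let $X(t,x)=\Phi_{\xi_1+\nu t}(x)-\Phi_{\xi_1}(x)$, and define
\[
\phi(x)=e^{\Phi_{\xi_1}(x)-\Phi_\zeta(x)}\sqrt{\frac\Lambda{2\pi}}\int_{-t_0}^{t_0}e^{X(t,x)-\Lambda t^2/2}\,dt .
\]
Then $g\phi$ is a superposition of the functions $g_\lambda$. By \eqref{eq:null}, $u_\varphi=\Re(e^{i\varphi}g\phi)$ is null.

Let $|x-x_0|\le Cr$. For complex $|t|\le3t_0$, the first two $t$-derivatives of $X$ are $\bigO(r)$. So the exponent has a unique critical point $t_*$ in this disc, and $t_*=\partial_tX(0,x)/\Lambda+\bigO(r^2/\Lambda^2)$. The critical value is
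\[
\Psi(x)=\frac{(\partial_tX(0,x))^2}{2\Lambda}+\bigO\Big(\frac{r^3}{\Lambda^2}\Big)=\delta a'\Big(\frac{\ell(x)}r\Big)^2+\bigO(\varepsilon\delta).
\]

Move the contour to $t_*+[-t_0,t_0]$. At the point $t_*+t$ the exponent equals $\Psi-\frac12\Lambda t^2(1+\bigO(\varepsilon))$. The two short connecting segments and the Gaussian tails give a relative error $\bigO(\sqrt\Lambda e^{-c\Lambda})=\bigO(1/\Lambda)=\bigO(\varepsilon)$. Hence
\[
\phi=e^{\Phi_{\xi_1}-\Phi_\zeta+\Psi}\,(1+\bigO(\varepsilon)).
\]

Since $t_*$ is a critical point, $\nabla_x\Psi=(\nabla_xX)(t_*,x)=\bigO(|t_*|)=\bigO(\varepsilon)$ on each rhombus. So the exponent in the last formula is Lipschitz in $x$ with constant $\bigO(\varepsilon)$. By (F2),
\[
F_{u_\varphi}=e^{i\varphi+\Phi_{\xi_1}-\Phi_\zeta+\Psi}(1+\bigO(\varepsilon)).
\]
Finally, $\Phi_{\xi_1}-\Phi_\xi=\delta a\ell/r+\bigO(\varepsilon\delta)$.
\end{proof}

\subsection{Improvement of flatness}

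\begin{lemma}\label{lem:flat}
There are $\kappa\in(0,\frac12)$ and $C_1,C_2\ge1$ with the following property. Let $u$ be null, and let $F_u$ have no zeros on $\overline{B(x_0,r)}\subset D_\Gamma$. Let $\delta>0$ and $\xi\in\D$ satisfy
\begin{equation}\label{eq:flathyp}
r\ge C_2\max(1,\delta),\qquad C_2|\xi-\zeta|\le\min(1,\delta),\qquad \osc_{B(x_0,r)}\big(\arg F_u-\Im(\Phi_\xi-\Phi_\zeta)\big)\le\delta .
\end{equation}
Then there is $\xi'$ such that
\begin{equation}\label{eq:flatconc}
|\xi'-\xi|\le C_1\delta/r,\qquad \osc_{B(x_0,\kappa r)}\big(\arg F_u-\Im(\Phi_{\xi'}-\Phi_\zeta)\big)\le\kappa\delta/2 .
\end{equation}
\end{lemma}

\begin{proof}
The constants $\kappa$ and $C_1$ are fixed at the end, in terms of $\theta_0$ and $\varrho$ only. Suppose that the statement fails with $C_2=j$ for every $j$. All the data, including the graph, $\Gamma$ and $\zeta$, may depend on $j$. For $|y|\le1$ define
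\[
v_j(y)=\delta^{-1}\big(\arg F_u-\Im(\Phi_\xi-\Phi_\zeta)\big)(x_0+ry)+\text{const},\qquad L_j(y)=\frac{\ell(x_0+ry)-\ell(x_0)}r ,
\]
where the constant is chosen so that $|v_j|\le1$.

By Lemma \ref{lem:est}, a subsequence of $L_j$ converges uniformly to a map $L$ with $L(0)=0$ and $c|y-y'|\le|L(y)-L(y')|\le C|y-y'|$. By invariance of domain, the image of $L$ contains a disc $\overline{B(0,c)}$.

Fix $q$ as in Lemma \ref{lem:model}. By \eqref{eq:flathyp}, the error in \eqref{eq:modelphase} is $\bigO(\delta/j)$. So, uniformly in $\varphi$,
\[
\arg(F_u/F_{u_\varphi})(x_0+ry)=\delta\big(v_j-q\circ L+o(1)\big)(y)+\text{const}-\varphi .
\]
Suppose that the maximum of $v_j-q\circ L$ over the closure of some open set exceeded its maximum over the boundary by a fixed positive amount, for arbitrarily large $j$. Then we could choose $\varphi$ so that the left-hand side is less than $\pi$ on the boundary and greater than $\pi$ somewhere inside. This contradicts Lemma \ref{lem:comp}. Exchanging $u$ and $u_\varphi$ gives the same statement for minima. The case $a'=0$ follows by uniform approximation.

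Thus the functions $v_j\circ L^{-1}$ on $\overline{B(0,c)}$ satisfy the hypothesis of Lemma \ref{lem:compact}. A subsequence converges locally uniformly to a harmonic function $v$ with $|v|\le1$. For $|z|\le c/2$ we have $v(z)=v(0)+\Im(az)+\bigO(|z|^2)$, where $|a|\le C_1$ and $C_1$ depends only on $c$.

Put $\xi'=\xi+a\delta/r$. Up to a constant, $(\Phi_{\xi'}-\Phi_\xi)(x_0+ry)=\delta(aL(y)+o(1))$. So the oscillation in \eqref{eq:flatconc} is at most $\delta(C\kappa^2+o(1))$. If $\kappa$ is small enough that $C\kappa\le1/4$ and $L(B(0,\kappa))\subset B(0,c/2)$, then \eqref{eq:flatconc} holds for large $j$. This is a contradiction.
\end{proof}

\subsection{Interior estimate}

\begin{prop}\label{prop:lip}
There are $\epsilon_0,r_0>0$ with the following property. Let $u$ be null, and let $F_u$ have no zeros on $\overline{B(x_0,r)}\subset D_\Gamma$, where $r\ge r_0$. If $\osc_{B(x_0,r)}\arg F_u\le\epsilon r$ with $0<\epsilon\le\epsilon_0$, then
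\[
|\log F_u(x)-\log F_u(x')|\le C\epsilon(1+|x-x'|)\qquad\text{for all } x,x'\in B(x_0,r/2).
\]
\end{prop}

\begin{proof}
Fix $x\in B(x_0,r/2)$. Let $r_*\ge4C_1C_2$ be a constant so large that $B(x,r_*)$ contains every piece within two steps of a piece containing $x$. Take $r_0=2r_*$, and put
\[
\rho_j=\kappa^jr/2,\qquad \delta_j=2\epsilon\max(2^{-j}\rho_j,\,4C_1C_2),\qquad \xi_0=\zeta .
\]
Let $J$ be the last index with $\rho_J\ge r_*$.

We apply Lemma \ref{lem:flat} successively on the discs $B(x,\rho_j)$, $j<J$, with the data $(\xi_j,\delta_j)$. This produces $\xi_{j+1}$. Note that $\kappa\delta_j/2\le\delta_{j+1}$ and
\[
|\xi_j-\zeta|\le\sum_{i<J}C_1\frac{\delta_i}{\rho_i}\le2\epsilon C_1\Big(2+4C_1C_2\cdot\frac2{r_*}\Big)\le8C_1\epsilon\le\frac{\delta_j}{C_2}.
\]
So \eqref{eq:flathyp} holds at every step, provided that $\epsilon_0$ is small. Since $\rho_J\le r_*/\kappa$, we obtain
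\[
\osc_{B(x,r_*)}\arg F_u\le\delta_J+C|\xi_J-\zeta|\rho_J\le C\epsilon .
\]

It remains to control $|F_u|$. The image of a middle triangle near $x$ lies in a sector of opening $C\epsilon$. By (F3) it is a point or a triangle with angles at least $c$. So its diameter is at most $C\epsilon$ times its distance from $0$. The image of a star is the convex hull of the image of its chain, which consists of a bounded number of sides of such triangles. Hence $\log F_u$ oscillates by at most $C\epsilon$ on every piece that meets $B(x_0,r/2)$. Summing along the segment from $x$ to $x'$ gives the result.
\end{proof}

\subsection{Asymptotics of the inverse Kasteleyn matrix}

\begin{prop}\label{prop:green}
There is $\epsilon_1>0$ with the following property. Suppose that $1/n\le\epsilon\le\epsilon_1$ and $\osc_j(h-h_\zeta)(f_j)\le\epsilon n$. Then for $|w-o|\le n/8$ and $|b-w|\le c\,\epsilon^{-1/2}$,
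\[
\big|K_I^{-1}(b,w)-G_\zeta(b,w)\big|\le C\sqrt\epsilon\,\left|\frac{g(b)}{g(w)}\right| .
\]
\end{prop}

\begin{proof}
Multiply $g$ by a positive constant so that $|g(w)|=1$. Put $u=K_I^{-1}(\cdot,w)$ and $Q=\max_{\Delta_w}|F_u|$.

\emph{Step 1: the space $V$.} Let $u_0\in V\setminus\{0\}$. By Lemma \ref{lem:vanishing}, $F_{u_0}$ has no zeros and $\osc_\Gamma\arg F_{u_0}\le C\epsilon n$. By the maximum principle stated after Lemma \ref{lem:comp}, the same bound holds in $D_\Gamma$. Apply Proposition \ref{prop:lip} on $B(o,n/2)$. It shows that for $r=c/\epsilon\le n/8$, with $c$ small,
\begin{equation}\label{eq:harnack}
|F_{u_0}(x)|\le2|F_{u_0}(x')|\qquad\text{for all }x,x'\in\overline{B(w,r)} .
\end{equation}

\emph{Step 2: an upper bound.} We claim that $|F_u|\le2Q$ on $\overline{B(w,r)}$. Suppose that $|F_u(x)|>2Q$ at a point $x$ of this disc. By \eqref{eq:solv} there is $u_0\in V$ with $F_{u_0}(x)=F_u(x)$. By \eqref{eq:harnack}, $|F_{u_0}|>Q$ on $\Delta_w$, so $F_{u_0-u}$ has no zeros there. The function $u_0-u$ is alternating, since it agrees with $u_0$ on $I$. But $F_{u_0-u}(x)=0$, contrary to part 1 of Lemma \ref{lem:vanishing}.

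\emph{Step 3: subtraction of the pole.} The function $v=u-G_\zeta(\cdot,w)$ is null. By \eqref{eq:est} and (F2),
\begin{equation}\label{eq:FG}
|F_u(x)-F_v(x)|\le\frac C{1+|x-w|}.
\end{equation}
So $|F_v|\le Q':=2Q+C$ on $\overline{B(w,r)}$, and we may assume $Q'\ge1$. The null function $v+\Re(2Q'g)$ has scalar function $F_v+2Q'$. This has no zeros on the disc, and its argument oscillates by at most $\pi/3$. Proposition \ref{prop:lip} gives
\begin{equation}\label{eq:Fv}
|F_v(x)-F_v(w)|\le CQ'/\sqrt r\qquad\text{for }|x-w|\le\sqrt r .
\end{equation}

\emph{Step 4: the constant term.} By \eqref{eq:FG} and \eqref{eq:Fv}, we have $|F_u-F_v(w)|\le CQ'/\sqrt r$ on the circle $|x-w|=\sqrt r$. If $|F_v(w)|$ were larger than this bound, $F_u$ would have no zeros on the circle and winding number $0$ along it. Part 3 of Lemma \ref{lem:vanishing} rules this out. Hence $|F_v|\le CQ'/\sqrt r$ on $B(w,\sqrt r)$.

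On $\Delta_w$ this gives $Q\le C+CQ'/\sqr t r$, so $Q'\le C$ if $\epsilon_1$ is small. Since $v(b)=\Re(g(b)F_v(b))$, the proposition follows.
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:unique} and \ref{thm:domains}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

Replace $\epsilon$ by $\epsilon+1/n$. By \eqref{eq:est}, the quantity \eqref{eq:corr} is bounded in terms of $\theta_0$, $\varrho$ and $R$. So we may assume that $\epsilon$ is small in terms of these parameters.

Condition on the edges of $M$ that do not meet $W_\Gamma$. This determines $I$, and by \eqref{eq:bdheight} it determines $\osc_j(h-h_\zeta)(f_j)$. All the faces $f_j$ lie in $\mathcal A$, so this oscillation is at most $\epsilon n$ with probability at least $1-\delta$.

By the Gibbs property and (K1), the conditional correlations are given by \eqref{eq:corr} with $K_I^{-1}$ in place of $G_\zeta$. The ratios $|g(b)/g(w)|$ are bounded for $b,w\in B(o,R)$. So on the event above, Proposition \ref{prop:green} shows that the two determinants differ by $\bigO(\sqrt\epsilon)$. Taking the expectation proves the theorem. \qed

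\subsection{Proof of Theorem \ref{thm:unique}}

We first record a standard bound. Consider the dimer model on a finite subgraph that contains $\G\cap U$, for a disc $U$. If two faces $f,f'$ are joined by a dual path of length $d$ well inside $U$, then
\begin{equation}\label{eq:var}
\Var\big(h(f)-h(f')\big)\le d .
\end{equation}
Indeed, the union of two independent samples consists of double edges and disjoint cycles. Given the union, the cycles are split between the two samples by independent fair coins. Each cycle contributes $0$ or $\pm1$ to the difference of the two height increments, and at most $d$ cycles cross the path.

Height functions are uniformly Lipschitz. So \eqref{eq:var} and Chebyshev's inequality, applied on a finite net, show that $h-\mathbb Eh$ has oscillation $o(n)$ in probability on sets of diameter $\bigO(n)$.

\emph{Uniqueness.} Take any Gibbs measure as in the theorem, and apply Theorem \ref{thm:main} with $n\to\infty$ and then $\epsilon\to0$. Its correlations equal \eqref{eq:corr}, and they determine the measure.

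\emph{Existence.} The function $\omega_\zeta$ in \eqref{eq:omega} sums to $1$ at each vertex. So there is a function $H$ on the faces, with values in $[0,1)$, such that $H(f'_e)-H(f_e)\equiv\omega_\zeta(e)\pmod 1$. The numbers $\omega_\zeta(e)-H(f'_e)+H(f_e)$ are integers in $(-1,2)$, and they sum to $1$ at each vertex. They therefore define a perfect matching $M_0$ of $\G$, whose height function is $h_\zeta-H$.

Consider the dimer model on the subgraph induced by the dimers of $M_0$ that meet $B(0,n+20)$. Each of its configurations extends by $M_0$ to all of $\G$, so $\osc_{\mathcal A}(h-h_\zeta)\le C$ surely. By Theorem \ref{thm:main}, these measures converge locally as $n\to\infty$. The limit is a Gibbs measure with correlations \eqref{eq:corr}. Its mean height is $h_\zeta$ by \eqref{eq:omega}, and it inherits \eqref{eq:var}. Hence $n^{-1}\osc_{B(0,n)}(h-h_\zeta)\to0$ in probability. \qed

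\subsection{Proof of Theorem \ref{thm:domains}}

Part 1 follows from the Arzel\`a-Ascoli theorem, applied to the rescaled mean heights, and from \eqref{eq:var}.

For part 3, fix $\epsilon>0$. By differentiability there is a small $\rho$ such that $\mathfrak h(x)-s(\zeta)\cdot x$ oscillates by at most $\epsilon\rho/2$ on $B(x_0,2\rho)$. By part 1 and Regularity Condition \ref{cond:hom}, the oscillation of $h-h_\zeta$ on $B(x_n,\rho n+20)$ is then at most $\epsilon\rho n$ with probability tending to $1$. Apply Theorem \ref{thm:main} with centre $x_n$ and radius $\rho n$, and let $n\to\infty$ and then $\epsilon\to0$.

It remains to prove part 2 and the statement about $s$. By Vitali's theorem, $\Phi^\infty_\zeta$ is holomorphic in $\zeta$, and $\partial_\zeta\Phi_\zeta^\infty(x)=\lim_n\ell(nx)/n$. This real-linear map is invertible by \eqref{eq:est}. So $s$ is a local diffeomorphism, and $\mathcal L$ is open. Since $0<\omega_\zeta<1$, the functions $h_\zeta$ are Lipschitz on the faces uniformly in $\zeta\in\D$, and $\mathcal L$ is bounded.

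Let $\mathfrak h$ be differentiable at $x_0$, and let $\mathcal S$ be the convex hull of $\mathcal L\cup\{\nabla\mathfrak h(x_0)\}$. We claim that
\begin{equation}\label{eq:proper}
\operatorname{dist}(s(\zeta),\partial\mathcal S)\le C(1-|\zeta|)
\end{equation}
for $|\zeta|$ close to $1$. In the rest of this proof the constants depend only on $\theta_0$.

Let $f$ be a face. Let its white and black neighbours lie in the directions $\psi_j$ and $\varphi_j$ from $f$, ordered as $\psi_1<\varphi_1<\psi_2<\cdots$. The edge $e$ between the directions $\varphi_j$ and $\psi_{j+1}$ has $f_e=f$. Its arc from $\alpha_e$ to $\alpha'_e$ is the complement of the angular interval $(\varphi_j,\psi_{j+1}+\pi)$. Consecutive intervals overlap by at least $\theta_0$. So for one of these edges the arc is at distance at least $\theta_0/2$ from $\bar\zeta/|\zeta|$, and then $\omega_\zeta(e)\le C(1-|\zeta|)$.

Starting at a face nearest to $nx_0$, move from $f_e$ to $f'_e$ across such edges $m=\lfloor\rho n\rfloor$ times. Along this path, the increment of any height function, and of any $h_\xi$, is at least $-\sum\theta_e/\pi$. The increment of $h_\zeta$ is at most $-\sum\theta_e/\pi+Cm(1-|\zeta|)$. This is at most $-cm$, so the endpoints of the path are at distance at least $cm-C$.

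Let $n\to\infty$ and then $\rho\to0$ along subsequences. The displacement divided by $m$ converges to a vector $v$ with $|v|\ge c$, and
\[
(s'-s(\zeta))\cdot v\ge-C(1-|\zeta|)
\]
for $s'=\nabla\mathfrak h(x_0)$ and for every $s'\in\mathcal L$. The inequality then holds for all $s'\in\mathcal S$, which proves \eqref{eq:proper}.

Thus $s$ is a proper local diffeomorphism from $\D$ to the interior of $\mathcal S$. It is a covering of a convex set, and hence a bijection. So $\mathcal L$ is the interior of $\mathcal S$, it is convex, and $\nabla\mathfrak h(x_0)\in\overline{\mathcal L}$. \qed

\section{Proof of the vanishing lemma}\label{sec:vanishing}

Put $\gamma_j=\sigma_jg(b_j)$. By \eqref{eq:chord} and the choice of the signs, $\gamma_{j+1}/\gamma_j$ is a negative multiple of the ratio of two consecutive sides of the convex polygon of $w_j$. Hence
\begin{equation}\label{eq:vartheta}
\arg(\gamma_{j+1}/\gamma_j)=-\vartheta_j,\qquad 0<\vartheta_j<\pi,
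\end{equation}
where $\vartheta_j$ is an interior angle of that polygon.

\subsection{Angles along the boundary}

\begin{lemma}\label{lem:angles}
We have $\sum_{j=1}^N\vartheta_j=(k-1)\pi$, and in particular $k\ge2$. For $i<l\le i+N$,
\[
\sum_{j=i+1}^l\vartheta_j=\pi\,\#\{i<j\le l:b_j\in I\}+\pi(h-h_\zeta)(f_l)-\pi(h-h_\zeta)(f_i)+\bigO(1).
\]
\end{lemma}

\begin{proof}
At $\zeta=0$ the angle $\vartheta_j$ equals $\vartheta_j^0=\pi-\theta_{w_jb_j}-\theta_{w_jb_{j+1}}$. By continuity in $\zeta$,
\[
\vartheta_j=\vartheta^0_j-\Im\big(\Phi_\zeta(b_{j+1})-\Phi_\zeta(b_j)\big).
\]
Since $\theta_e/\pi$ sums to $1$ at each vertex, we have $\sum_{j=1}^N\Theta_j=k\pi$. In view of \eqref{eq:bdheight}, it suffices to show that the sums of $\Theta_j-\vartheta_j^0$ over intervals of length at most $N$ are bounded, and that the sum over a period is $\pi$.

We compute the turning angles of the polygon $\Gamma$. Let $\varphi_j^+$ be the angle at $b_j$ in the triangle $b_jz_jf_j$, and let $\varphi_j^-$ be the angle at $b_j$ in the triangle $b_jz_{j-1}f_{j-1}$. The angle of $\Gamma$ at $b_j$, measured on the outside, is $2\Theta_j+\varphi_j^-+\varphi_j^+$. The outside angle at $z_j$ is $(2\theta_{w_jb_j}-\varphi_j^+)+(2\theta_{w_jb_{j+1}}-\varphi_{j+1}^-)$. So the turning angles at $b_j$ and $z_j$ are
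\[
2\Theta_j+\varphi_j^-+\varphi_j^+-\pi\qquad\text{and}\qquad\pi-2\vartheta_j^0-\varphi_j^+-\varphi_{j+1}^- .
\]
Their sum over an interval is $2\sum(\Theta_j-\vartheta_j^0)+\bigO(1)$. Over a period there is no error term, and the total turning is $2\pi$. This gives the sum over a period.

Now consider a simple subarc of $\Gamma$ from $x$ to $x'$. By Hopf's secant argument, its total turning is the sum of the increments of $\arg(z-x)$ and of $\arg(x'-z)$ as $z$ runs along it. The ray from $x$ that points away from $o$ can meet $\Gamma$ only within a bounded distance of $x$, and hence meets a bounded number of its segments. So the first increment is $\bigO(1)$. The same argument applies to the second.
\end{proof}

\subsection{Sign changes and the phase of $F_u$}

For a generic function $u$, put $x_j=\sigma_ju(b_j)$. Let $S(i,l)$ be the number of $j\in(i,l]$ with $x_jx_{j+1}<0$, and let $S=S(0,N)$. By \eqref{eq:vartheta} and Lemma \ref{lem:angles},
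\begin{equation}\label{eq:period}
\gamma_{j+N}=(-1)^{k-1}\gamma_j,\qquad x_{j+N}=(-1)^{k-1}x_j .
\end{equation}

\begin{lemma}\label{lem:winding}
Let $u$ be generic. The increment of $\arg F_u$ along $\Gamma$ from $z_i$ to $z_l$ is
\[
\sum_{j=i+1}^l\vartheta_j-\pi S(i,l)+\bigO(1),
\]
and the winding number of $F_u$ along $\Gamma$ is exactly $(k-1-S)/2$.
\end{lemma}

\begin{proof}
We build a curve in $\C\setminus\{0\}$ from two kinds of pieces. Along $\Gamma$ from $z_{j-1}$ to $z_j$ we take $\gamma_jF_u$. By (F1), this piece has constant real part $x_j\neq0$. At $z_j$ we insert the segment
\[
\big((1-t)\gamma_j+t\gamma_{j+1}\big)F_u(z_j),\qquad 0\le t\le1 .
\]
Along it the real part moves affinely from $x_j$ to $x_{j+1}$, and by \eqref{eq:vartheta} the argument decreases by $\vartheta_j$.

So the curve crosses the imaginary axis once for each sign change, always clockwise. Its argument therefore changes by $-\pi S(i,l)+\bigO(1)$. By \eqref{eq:period}, the change over a period is exactly $-\pi S$. On the other hand, this change equals the increment of $\arg F_u$ minus $\sum\vartheta_j$.
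\end{proof}

\subsection{Proof of Lemma \ref{lem:vanishing}}

Extend the indices of $I$ by $i_{m+k}=i_m+N$. By \eqref{eq:y} and \eqref{eq:period}, $y_m=(-1)^mx_{i_m}$ for all $m\in\Z$.

\paragraph{Proof of parts 1 and 2}
Let $u$ be generic first. Since $u$ is alternating, the sequence $y_m$ changes sign exactly once in a period. So $x_{i_m}x_{i_{m+1}}<0$ for $k-1$ of the $k$ values of $m$ in a period, and $S\ge k-1$. By Lemma \ref{lem:winding}, the winding number of $F_u$ along $\Gamma$ is at most $0$. By Lemma \ref{lem:arg}, it equals the number of zeros of $F_u$. Hence there are no zeros, and $S=k-1$.

It follows that $x_j$ changes sign exactly once between consecutive points of $I$, except in one interval of each period. So $S(i,l)=\#\{i<j\le l:b_j\in I\}+\bigO(1)$. Lemmas \ref{lem:angles} and \ref{lem:winding} now give
\[
\arg F_u(z_j)=\pi(h-h_\zeta)(f_j)+\text{const}+\bigO(1).
\]
Between consecutive points $z_j$, the argument varies by less than $\pi$, by (F1). This proves part 2 for generic $u$.

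For general $u$, the hypotheses are preserved when we subtract $\Re(ag)$ with $a$ small. If $F_u$ had a zero, part 2 of Lemma \ref{lem:arg} would give a generic function of this form whose scalar function has a zero, which is impossible. So part 1 holds, and part 2 follows by continuity.

\paragraph{Proof of part 3}
The function $u$ does not vanish identically on $\Gamma$. Otherwise its extension by zero would satisfy $Ku=\delta_w$ on all of $\G$. Summing this equation against $1/g$ and using \eqref{eq:null} would give $1/g(w)=0$. So $u(b_{j_0})\ne0$ for some $j_0$, and $b_{j_0}\notin I$.

Null functions can take arbitrary values on $I$, and $u=0$ there. So we can add to $u$ an arbitrarily small null function such that the signs of $x_j$ alternate along the $k+1$ indices formed by $j_0$ and the next $k$ indices $i_m$. After a further small perturbation the function is also generic. It has $S\ge k$, so its winding number along $\Gamma$ is negative by Lemma \ref{lem:winding}.

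Apply Lemma \ref{lem:arg} to the region between the circle and $\Gamma$. It shows that the winding number along the circle is at most the one along $\Gamma$. The small perturbation does not change the winding number along the circle, and this completes the proof. \qed

\appendix

\section{A compactness lemma}\label{app:compact}

The next lemma assumes no equicontinuity. Its proof adapts Serrin's proof of the Harnack inequality in the plane \cite{Ser}.

\begin{lemma}\label{lem:compact}
Let $v_j$ be continuous functions on a closed disc $\overline B$, with $|v_j|\le1$. Suppose that for every real harmonic polynomial $q$ of degree at most $2$, and for both signs,
\begin{equation}\label{eq:approxmax}
\max_{\overline\Omega}\pm(v_j-q)\le\max_{\partial\Omega}\pm(v_j-q)+o(1),
\end{equation}
uniformly in open sets $\Omega\subset B$. Then a subsequence converges locally uniformly in $B$ to a harmonic function.
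\end{lemma}

\begin{proof}
By compactness, \eqref{eq:approxmax} is also uniform over bounded sets of polynomials $q$. Pass to a subsequence along which the graphs of $v_j$ converge in the Hausdorff metric. Let $\underline v\le\overline v$ be the lowest and the highest values in the limit set. These functions are lower and upper semicontinuous, respectively.

Suppose that a $C^2$ function with positive Laplacian touches $\underline v$ from below at $z_0$. Then near $z_0$ we have $\underline v\ge q+\beta|z-z_0|^2$, with equality at $z_0$, for some harmonic quadratic $q$ and some $\beta>0$. This contradicts \eqref{eq:approxmax} on a small disc around $z_0$. So $\underline v$ is a viscosity supersolution, that is, it is superharmonic. In the same way $\overline v$ is subharmonic. It remains to prove that $\underline v=\overline v$.

Suppose that $\underline v(z_0)<t<\overline v(z_0)$. For small $\rho$, let $m_\rho$ be the minimum of $\underline v$ on $\overline{B(z_0,2\rho)}$. Then $m_\rho<t$, and $m_\rho\to\underline v(z_0)$ as $\rho\to0$. Choose $z_j\to z_0$ with $v_j(z_j)\to\overline v(z_0)$. By \eqref{eq:approxmax} with $q=0$, for large $j$ the component of $\{v_j>t\}$ that contains $z_j$ leaves $B(z_0,3\rho/2)$. So it contains a simple arc $\gamma_j$ from $z_j$ to the circle $|z-z_j|=\rho$ that meets this circle only at its end.

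Use a similarity to choose coordinates $x_1+ix_2$ in which this circle is the unit circle and $\gamma_j$ runs from $0$ to $i$. Put
\[
P_\pm=\big\{\tfrac14\pm x_1>|x_2-\tfrac12|\big\},\qquad q_\pm=\big(\tfrac14\pm x_1\big)^2-\big(x_2-\tfrac12\big)^2 .
\]
The harmonic polynomial $q_\pm$ vanishes on $\partial P_\pm$. It lies between $0$ and $2$ on $P_\pm\cap\D$, and it is at least $1/80$ on $B(i/2,1/10)$.

Let $z\in B(i/2,1/10)\setminus\gamma_j$, and let $\Omega_\pm$ be the component of $(P_\pm\cap\D)\setminus\gamma_j$ that contains $z$. The set $\overline{P_\pm}$ meets the unit circle only where $\pm x_1>0$, and it does not meet the segment $[-i,0]$. If the closures of both $\Omega_+$ and $\Omega_-$ met the unit circle, some path in $\overline\D$ would join the right and left half circles without meeting $[-i,0]\cup\gamma_j$. This is impossible.

So for one of the two signs, $\partial\Omega_\pm\subset\gamma_j\cup\partial P_\pm$. On this boundary we have $v_j-\frac12(t-m_\rho)q_\pm\ge m_\rho-o(1)$. By \eqref{eq:approxmax},
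\[
v_j(z)\ge m_\rho+\frac{t-m_\rho}{160}-o(1).
\]
The same bound holds trivially for $z\in\gamma_j$.

Along a further subsequence the similarities converge. So $\underline v\ge m_\rho+(t-m_\rho)/160$ on a disc of radius $\rho/10$ inside $B(z_0,2\rho)$. The mean value inequality for $\underline v$ on $B(z_0,2\rho)$ gives
\[
\underline v(z_0)\ge m_\rho+\frac{t-m_\rho}{64000}.
\]
Letting $\rho\to0$, we get $\underline v(z_0)\ge t$, a contradiction.
\end{proof}

\end{document}
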